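# Large motion forces an asymmetric 2-colouring: Babai's problem for finite graphs of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a function $f$ such that every finite connected graph of maximum degree $d$ and motion greater than $f(d)$ has an asymmetric 2-colouring. This answers a question of Babai for all finite graphs. More generally, a finite permutation group whose point stabilisers do not involve $A_d$ has a subset with trivial stabiliser, provided its minimal degree is large in terms of $d$ alone. A short appendix disproves Cameron's Greedy Conjecture.

## 1. Introduction

Let a group $G$ act on a set $\Omega$. A colouring of $\Omega$ is *asymmetric* if every element preserving it acts trivially. We identify a 2-colouring with its set of black points. The *motion*, or minimal degree, $\mu(G)$ of a permutation group is the least number of points moved by a non-identity element, with $\mu(1)=\infty$. For a graph, these terms refer to its automorphism group.

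Babai asked whether there is a function $f$ such that every connected graph of maximum degree at most $d$ and motion greater than $f(d)$ has an asymmetric 2-colouring (see [IKPW]).

**Previous results.** The Motion Lemma [CNS, RS] gives an asymmetric 2-colouring when $\mu(G)>2\log_2|G|$. That threshold is not bounded in terms of $d$. Babai's question has a positive answer

- for $d\le 3$ [HIKST];
- for claw-free graphs with $d=4$ [IKPW];
- for finite 4-valent vertex-transitive graphs [LV].

Babai [Ba] proved Tucker's conjecture, which is the case of connected locally finite graphs with infinite motion. To my knowledge the question for finite graphs was open for every $d\ge4$.

For permutation groups, Gluck [Gl] proved that groups of odd order have asymmetric subsets. Babai [Ba] proved that every soluble group has a set-stabiliser with bounded orbits, and Sabatini [Sa] obtained the sharp bound $6$.

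**New results.** For $d\ge5$, let $\Gamma_d$ be the class of finite groups with no section isomorphic to $A_d$.

**Theorem 1.** *There is a function $f$ such that every finite connected graph of maximum degree at most $d$ and motion greater than $f(d)$ has an asymmetric 2-colouring.*

**Theorem 2.** *There is a function $F$ such that every finite permutation group $G$ with point stabilisers in $\Gamma_d$ and $\mu(G)>F(d)$ has an asymmetric subset.*

In particular, every finite soluble permutation group whose minimal degree exceeds an absolute constant has a regular orbit on the power set.

Theorem 2 implies Theorem 1. The pointwise stabilisers of the balls around a vertex form a normal series of the vertex stabiliser, and each factor embeds in a direct power of $S_d$. So the vertex stabiliser lies in $\Gamma_{\max(5,d+1)}$.

The function $f$ must be unbounded, as is shown by a star with $d$ legs of length $\lceil\log_2d\rceil-1$. The function obtained here is very large. The question as stated in [IKPW] also covers infinite graphs of finite motion, which are not treated here.

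**Method.** One ingredient comes from the way Huang and Roney-Dougal [HR, §4] find the smallest two-point stabilisers in groups of diagonal type. They view a point as a partition. The best partition is slightly unbalanced: a few parts of exceptional size can be recognised, and they pin down the group permuting the parts at little cost. Other partitions are ruled out by moving one point between parts.

We adapt the second step. Section 4, which resembles the first, makes a sparse set of minimal blocks recognisably unbalanced, which forces bounded orbits. Section 5 shows that this constraint is harmless. Section 6 takes a minimal stabiliser subject to the constraint, and shows that it is trivial by moving points between the colour classes.

Using inequivalent colourings of blocks as new colours is a standard device [Gl, Ba, Sa]. The commutator arguments in Section 5 are in the style of Bochert.

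## 2. Preliminaries

All groups and sets are finite, and $A_S$ denotes a setwise stabiliser. The class $\Gamma_d$ is closed under subgroups, quotients and extensions. A group with a subgroup of index at most $s$ in $\Gamma_d$ lies in $\Gamma_{d+s}$.

We use three published results, whose cited proofs rely on the classification of finite simple groups.

- **(F1)** A permutation group of degree $n$ in $\Gamma_d$ has order at most $d!^{(n-1)/(d-1)}\le d^n$ [Ma].
- **(F2)** A transitive group $A$ of degree $n$ has an asymmetric colouring with at most $48|A|^{1/n}$ colours [DHM]. Hence $48d$ colours suffice for any action of a group in $\Gamma_d$.
- **(F3)** There is a function $b(d)$ such that a primitive group with point stabilisers in $\Gamma_d$ has a base of size at most $b(d)$ ([BS], extending [GSS]). A *base* is a set with trivial pointwise stabiliser.

We also use the elementary bounds
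$$|\operatorname{supp}[g,h]|\le2|\operatorname{supp}g|,\qquad |\operatorname{supp}[g,h]|\le3|\operatorname{supp}g\cap\operatorname{supp}h|.\tag{1}$$
A 2-coloured set is *heavy* if more than half of its points are black.

**Lemma 3.** *Given $d$ and $K$, there is $n=n(d,K)$ with the following property. Every primitive group of degree greater than $n$ with point stabilisers in $\Gamma_d$ has non-empty asymmetric subsets of $K$ consecutive sizes, all contained in one set of at most $n$ points.*

*Proof.* Let $b=b(d)$, let $k$ be large, and put $n=kb^2$. A random translate of a base of size $b$ meets a given set of fewer than $kb$ points with probability less than $1$. So there are disjoint bases $X_1,\dots,X_k$ of size $b$. Let $S$ be a uniformly random subset of their union $Y$.

If $S$ contains $X_i$, then any element stabilising $S$ maps $X_i$ into $Y$. At most $k(kb)^b$ elements map some $X_i$ into $Y$. Each non-identity element moves at least $k$ points of $Y$, so it stabilises $S$ with probability at most $2^{-k/2}$. Thus $S$ fails to be asymmetric with probability at most
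$$(1-2^{-b})^k+k(kb)^b2^{-k/2}.$$
This is exponentially small in $k$, whereas each size within $K$ of $kb/2$ occurs with probability of order $k^{-1/2}$. ∎

A *chain* for a transitive group is a maximal chain of blocks $\{x\}=B_0\subset B_1\subset\cdots$ ending in the whole set. The *children* of a translate of $B_{j+1}$ are the translates of $B_j$ inside it. The stabiliser of such a block acts primitively on its children.

**Lemma 4.** *Given $d$ and $K$, there is $s=s(d,K)$ with the following property. For every chain of a transitive group of degree greater than $s$ with point stabilisers in $\Gamma_d$, one of the following holds.*

*(a) $B_K$ is defined and $|B_K|\le s$.*

*(b) For some $j$ we have $|B_j|\le s$, and the group induced on the children of $B_{j+1}$ has non-empty asymmetric subsets of $K$ consecutive sizes. These all lie in a set $\mathcal Y$ of at most $s$ children which omits some child.*

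*Proof.* Put $s_0=1$, $s_{j+1}=s_j\,n(d+s_j,K)$ and $s=s_K$. If (a) fails, then $|B_j|\le s_j$ and $|B_{j+1}|>s_{j+1}$ for some $j<K$. The stabiliser of $B_j$ lies in $\Gamma_{d+s_j}$, so Lemma 3 gives (b). ∎

## 3. Two reductions

**Lemma 5.** *It suffices to prove Theorem 2, for every $d$, under the stronger hypothesis $G\in\Gamma_d$.*

*Proof.* Assume that case. Let $G\le\operatorname{Sym}(\Omega)$ have point stabilisers in $\Gamma_d$ and large motion. Put $t=48d+1$ and $s=s(d,t)$. If $G$ has an orbit of length at most $s$, then $G\in\Gamma_{d+s}$ and we are done.

Otherwise apply Lemma 4 to an orbit. We choose a block $B$, a point $x$ and a set $R\subseteq B$ of bounded size, and colour $R$.

- In case (a), let $R=B=B_t$, with $B_0=\{x\}$. Make $x$ the only black point of $R$.
- In case (b), let $B=B_{j+1}$. Take a child $C\notin\mathcal Y$ and a point $x\in C$. Let $R$ be the union of $C$ and the members of $\mathcal Y$. Colour $C\setminus\{x\}$ white and the rest of $R$ black.

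The group $G_x\cap G_R$ lies in $\Gamma_d$ and acts faithfully on $\Omega\setminus R$ with motion at least $\mu(G)-|R|$. Colour $\Omega\setminus R$ asymmetrically for it. Call the resulting colouring of $\Omega$ $\Delta_0$.

We next define subsets $Y_1,\dots,Y_t$ of $B$ that lie in different $G$-orbits and have a common stabiliser $S$.

- In case (a), put $Y_i=\{x\}\cup(B_i\setminus B_1)$. The only translate of $B_1$ that meets $Y_i$ without lying in it is $B_1$. So the stabiliser of $Y_i$ is $S=G_x$.
- In case (b), take asymmetric sets $\mathcal S_1,\dots,\mathcal S_t\subseteq\mathcal Y$ of different positive sizes. Obtain $Y_i$ from $\Delta_0\cap B$ by switching all colours in each heavy child outside $\mathcal S_i$. The heavy children for $Y_i$ are exactly the members of $\mathcal S_i$. So the stabiliser $S$ of $Y_i$ consists of the elements stabilising every child of $B$ and also $\Delta_0\cap B$.

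Put $\Delta=(\Delta_0\setminus B)\cup Y_1$. In both cases $S\le G_x\cap G_R$ and $S\cap G_\Delta=1$.

Let $J$ be the set of translates $B'$ of $B$ for which $\Delta\cap B'=Y_i^g$ for some $i$ and some $g\in G$. Fix such an element $g=g(B')$, with $g(B)=1$. By (F2), there is a colouring $c\colon J\to\{1,\dots,t\}$ that is asymmetric for $S_J$ and gives colour $t$ to $B$ alone. For each $B'\in J$, replace $\Delta\cap B'$ by $Y_{c(B')}^{g(B')}$.

An element $h$ preserving the new colouring preserves $J$ and $c$. So it fixes $B$, lies in $S$, and therefore fixes every $B'\in J$. Hence $h\in S^{g(B')}$ for every $B'\in J$, so $h$ preserves $\Delta$. Thus $h=1$. ∎

From now on $G\in\Gamma_d$. Put $b=b(d)$ and $n_0=n(d,48d)$. A *minimal block* of an orbit is a block minimal among those with at least two points; it may be the whole orbit.

Suppose an orbit $O$ has a minimal block of size greater than $n_0$. By Lemma 3, this block has asymmetric subsets of $48d$ different sizes. Use them as the colours of an asymmetric colouring of its translates. The stabiliser of the resulting subset fixes $O$ pointwise. We may therefore delete $O$ and replace $G$ by its pointwise stabiliser, which does not decrease the motion.

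Repeating this, and deleting fixed points, we may assume the following.

> $\Omega$ has a $G$-invariant partition $\Sigma$ into *cells*. Each cell is a minimal block of its orbit and has between $2$ and $n_0$ points.

Cells of size two are called *pairs*.

## 4. A sparse set of marked cells

Put $t=96d+3$, $s=s(d,bt)$ and $s^*=bs$. Let $D\ge s^*$ be a parameter, to be fixed at the end of this section.

**Lemma 6.** *Let $A\in\Gamma_d$ act on a set, and let $r\in\mathbb Z/t\mathbb Z$. Let $X$ be a set of at most $b$ points, at least one of which lies in an orbit longer than $D$. Then there is a non-empty set $S$, contained in the union of the orbits longer than $D$, such that:*

- *$|S|\le s^*$ and $|S|\equiv r\pmod t$;*
- *each point of $S$ has $A_S$-orbit of length at most $2$;*
- *each point of $X$ has $A_S$-orbit of length at most $D$.*

*Proof.* Apply Lemma 4, with $K=bt$, to each orbit longer than $D$.

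In case (a), let $B=B_K$. Consider the sets $\{x_0,\dots,x_k\}$ for $1\le k\le K$, where $x_0=x$ and $x_i\in B_i\setminus B_{i-1}$. Only $x_0$ and $x_1$ share a translate of $B_1$. So the stabiliser of such a set fixes every $B_i$ with $i\ge1$, and every $x_i$ with $2\le i\le k$.

In case (b), let $B=B_{j+1}$. From each of the asymmetric sets of children, form a set by taking one point from each member. Its stabiliser fixes every child of $B$.

In either case $B$ has non-empty subsets of $bt$ consecutive sizes, all at most $s$. The stabiliser of each has orbits of length at most $2$ on the subset and at most $s$ on $B$.

Place such a subset in each translate of these blocks that meets $X$. There are at most $b$ of these translates, so we can choose the sizes to be distinct with sum congruent to $r$. Let $S$ be the union. Since the sizes are distinct, $A_S$ stabilises each chosen subset. ∎

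Put $E=D^{b+2}$ and $w=s^*(b+b\log_2E)$. Note that $w=O_d(\log D)$.

**Proposition 7.** *There are sets of cells $W_1,\dots,W_\ell$ with union $W$, and subgroups $G=H_0\ge H_1\ge\dots\ge H_\ell=G_W$, such that:*

1. *$|W_i|\le w$.*
2. *Each cell in $W_i$ has $H_{i-1}$-orbit longer than $D$. The group $H_i$ stabilises $W_i$ and has orbits of length at most $2$ on it.*
3. *All orbits of $G_W$ on $\Sigma$ have length at most $E$.*
4. *Each $W_i$ lies in one $G$-orbit, and those consisting of pairs come last.*

*Proof.* In this proof we consider only the action on $\Sigma$, and call its elements points. We treat the $G$-orbits longer than $E$ one at a time, leaving the orbits of pairs until last.

We place subsets called *patterns* in successive batches. The set $W_i$ is the union of the $i$th batch, and $H_i$ is the subgroup of $H_{i-1}$ stabilising each pattern in that batch. Write $H$ for the current group.

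Fix a chain for the current orbit $O$. The *leaves* are the translates of its first member with more than $D$ points. The *nodes* are the leaves and the translates of all later members. They form a tree with root $O$.

A node is *open* if it contains a pattern, and *active* if it contains a point whose $H$-orbit is longer than $E$. The group $H$ fixes every open node.

*Placing a pattern in an active leaf $B$.* By (F3), choose a base of size at most $b$ for the action of $G_B$ on the children of $B$. Form $X$ by taking one point from each member of this base. The pointwise stabiliser of $X$ has orbits of length at most $D$ on $B$.

Let $A=G_B$ if $B$ has more than $D$ images under $H$, and let $A=H_B$ otherwise. Some point of $X$ has $A$-orbit longer than $D$. In the first case this is because $A$ is transitive on $B$. In the second case, the pointwise stabiliser of $X$ in $H$ would otherwise have index at most $D^{b+1}$, and $B$ would be inactive.

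Lemma 6, applied to $A$ acting on $B$, gives a pattern $S\subseteq B$ whose size has any prescribed residue modulo $t$. In both cases its points have $H$-orbits longer than $D$, and $H_S\le A_S$. This gives (2). The orbits of $H_S$ on $B$ have length at most $D^{b+1}$, so $B$ becomes inactive.

To *open* an active unopened node $N$ *with label* $r\in\mathbb Z/t\mathbb Z$, place a pattern of size congruent to $r$ in an active leaf inside $N$. Give the label $r$ to every node from that leaf up to $N$.

*The batches.* If $O$ is active, the first batch for $O$ opens it with label $0$. While an active leaf remains, let $N$ be the smallest open node containing it, and let $r$ be the label of $N$. The set $\mathcal J$ of active unopened children of $N$ is non-empty and $H$-invariant. The next batch is as follows.

- **(A)** If $H$ acts non-trivially on $\mathcal J$, choose $J\subseteq\mathcal J$ whose pointwise stabiliser in $H$ acts trivially on $\mathcal J$. Choose $c\colon J\to\{1,\dots,48d\}$ asymmetric for $H_J$. Simultaneously open each $C\in J$ with label $r+c(C)$.
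- **(B)** Otherwise, open one member of $\mathcal J$ with label $r+48d+1$.

Since $H$ and $\mathcal J$ only shrink, (A) occurs at most once at each node. The process ends with no active leaf, which gives (3).

For (1), we choose $J$ as follows. Take a base of size at most $b$ for $G_N$ on the children of $N$, and put into $J$ those of its members that lie in $\mathcal J$. The other members are open or inactive, so each has at most $E$ images under $H$. The pointwise stabiliser of $J$ in $H$ therefore induces a group of order at most $E^b$ on the children. So at most $b\log_2E$ further members of $\mathcal J$ are needed.

*The stabiliser of $W$.* Clearly $H_\ell\le G_W$. For the converse, we first show that the labels can be read from $W$.

The label of an open leaf $B$ is $|W\cap B|$ modulo $t$. Any other open node, with label $r$ say, has exactly one child labelled $r$. Its other open children have labels in $\{r+1,\dots,r+48d+1\}$. Since $t=2(48d+1)+1$, the labels of the children determine $r$. Hence $G_W$ preserves labels.

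Let $g\in G_W\cap H_{i-1}$. We claim that $g$ fixes each node opened by the instruction for batch $i$. This is clear for a root and in case (B). In case (A), $g$ fixes $N$ and preserves labels, so it preserves $J$ and $c$, and hence fixes each member of $J$.

Following the unique child with the same label, we see that $g$ fixes each leaf used in the batch. So $g$ stabilises each of its patterns, and $g\in H_i$. By induction $G_W\le H_\ell$. ∎

**Lemma 8.** *There is $\varepsilon=O_d((\log D)^2/D)$ such that every $H_i$-invariant set $T\subseteq\Sigma$ contains at most $\varepsilon|T|$ cells of $\bigcup_{j>i}W_j$.*

*Proof.* We may assume that $T$ is an $H_i$-orbit longer than $D$. In a chain for $H_i$ on $T$, take consecutive blocks $C\subset B$ with $|C|\le D/2<|B|$. By (F1) and (F3), the group induced by $H_i$ on the translates of $C$ has order at most $(d|B|^b)^{|T|/|B|}$.

Suppose $j>i$ and $\beta\in W_j\cap T$. By Proposition 7(2), the translate of $C$ containing $\beta$ has more than two images under $H_{j-1}$ and at most two under $H_j$. So the order of the induced group at least halves at step $j$. The number of such $j$ is therefore at most
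$$\frac{|T|}{|B|}\log_2(d|B|^b)=O_d\!\left(\frac{|T|\log D}{D}\right).$$
Each contributes at most $w$ cells. ∎

Now fix $D$, depending only on $d$, so that $\varepsilon\le1/(24n_0^3)$.

Call the cells in $W$ *marked*, and put $H=G_W$. An *atom* is the union of the cells in one $H$-orbit on $\Sigma$. The atoms are $H$-invariant, they partition $\Omega$, and each has at most $a:=n_0E$ points.

## 5. No element hides in the marked cells

An element or subgroup of $H$ is *hidden* on an atom if, in that atom, it moves no point of any unmarked cell and at most two points of each marked cell.

**Proposition 9.** *For every $\rho\ge1$ there is $m(d,\rho)$ with the following property. If $\mu(G)>m(d,\rho)$ and $R$ is a union of atoms with $|R|\le\rho$, then no non-identity element of $H$ is hidden on every atom outside $R$.*

*Proof.* Suppose $g$ is such an element. We bound $\mu(G)$.

**Case 1: outside $R$, $g$ moves a point of a cell $\beta$ with $|\beta|\ge3$.**

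Choose such a cell $\beta\in W_i$ with $i$ least. By Proposition 7(4), every point moved by $g$ lies in $R$ or in a cell of $\bigcup_{j\ge i}W_j$. The element $g$ fixes a point of $\beta$, so it stabilises $\beta$ and induces a transposition on it. Since $G_\beta$ is primitive on $\beta$, it induces $\operatorname{Sym}(\beta)$.

Put $\theta=1/(6n_0^2)$. Let $\Lambda$ be the union of the $G_\beta$-orbits on $\Omega$ in which $\operatorname{supp}g$ has density at least $\theta$. As $|H_i:(H_i)_\beta|\le2$, the cells meeting $\Lambda$ lie in an $H_i$-invariant set of at most $2|\Lambda|$ cells. Lemma 8 gives
$$\theta|\Lambda|\le|\Lambda\cap\operatorname{supp}g|\le\rho+n_0w+2n_0\varepsilon|\Lambda|.$$
Since $2n_0\varepsilon\le\theta/2$, we get $|\Lambda|\le2(\rho+n_0w)/\theta$.

Among the elements of $G_\beta$ acting non-trivially on $\beta$, choose $u$ with smallest support. Let $h$ be uniformly random in $G_\beta$. Then $g^h$ induces a uniformly random transposition on $\beta$. As $\operatorname{Sym}(\beta)$ has trivial centre, $[u,g^h]$ acts non-trivially on $\beta$ with probability at least $n_0^{-2}$.

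The expected number of points of $\operatorname{supp}u\setminus\Lambda$ moved by $g^h$ is at most $\theta|\operatorname{supp}u|$. So there is an $h$ for which $[u,g^h]$ is non-trivial on $\beta$ and this number is at most $|\operatorname{supp}u|/6$. By (1) and the choice of $u$,
$$|\operatorname{supp}u|\le|\operatorname{supp}[u,g^h]|\le3|\Lambda|+\tfrac12|\operatorname{supp}u|.$$
Hence $\mu(G)\le6|\Lambda|$, which is bounded in terms of $d$ and $\rho$.

**Case 2: outside $R$, $g$ moves only points of marked pairs.**

Suppose that $\mu(G)>16\rho+8w$. Let $Q_i$ be the union of the pairs in $W_1\cup\dots\cup W_i$. The size of $\operatorname{supp}g\setminus Q_i$ exceeds $4\rho$ for $i=0$, is at most $\rho$ for $i=\ell$, and drops by at most $2w$ at each step. Choose $i$ so that $Z=\operatorname{supp}g\setminus Q_i$ has size $z$ with
$$4\rho<z\le4\rho+2w.$$

By Proposition 7(2), $H_i$ acts on $Q_i$ as a subgroup of a direct power of $C_2\wr C_2$. This group has nilpotency class at most $2$. So for $h,h'\in H_i$, the commutator $[[g,h],h']$ is trivial on $Q_i$. By (1) it moves at most $4z<\mu(G)$ other points, so it is the identity.

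Thus $[g,h]$ is central in $H_i$. The set $T_h=\operatorname{supp}[g,h]\setminus Q_i$ is therefore $H_i$-invariant. It has at most $2z$ points and contains $Z\setminus Z^h$.

Let $T'$ be the union of the $H_i$-orbits on $\Omega$ in which $Z$ has density at least $1/2$, so that $|T'|\le2z$. For random $h\in H_i$, each point of $Z\setminus T'$ lies outside $Z^h$ with probability greater than $1/2$. So for some $h$, the $H_i$-invariant set $T'\cup T_h$ contains at least $z/2$ points of $Z$.

Each of these points lies in $R$ or in a pair of $\bigcup_{j>i}W_j$. At most $4z$ cells meet $T'\cup T_h$, so Lemma 8 gives
$$z/2\le\rho+8\varepsilon z<z/4+z/4,$$
a contradiction. ∎

## 6. Switching colours

Call $\Delta\subseteq\Omega$ *admissible* if its heavy cells are exactly the marked cells. Admissible colourings exist, and each satisfies $G_\Delta\le G_W=H$. It remains to find one with $H_\Delta=1$.

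**Lemma 10.** *Let $\Delta$ be admissible, let $B$ be an atom, and let $M\trianglelefteq A\le H$. Suppose that $M$ stabilises $\Delta\cap B$ and is not hidden on $B$. Then there is an admissible $\Delta'$, equal to $\Delta$ outside $B$, such that $A_{\Delta'\cap B}$ is a proper subgroup of $A_{\Delta\cap B}$.*

*Proof.* The $M$-orbits in $B$ are monochromatic, and $A$ permutes them. Consider the following move.

> Choose a cell $\beta\subseteq B$ and a non-empty monochromatic set $T\subseteq\beta$ containing no $M$-orbit. Switch the colours on $T$. If $M$ stabilises $\beta$, optionally switch all colours on $\beta$ afterwards.

After the move, the $M$-orbits in $B$ showing both colours are exactly those meeting $T$. Moreover $T$ is the set of their points of one particular colour. So an element of $A$ preserving the new colouring of $B$ stabilises $T$, hence $\beta$, and hence the old colouring of $B$. The inclusion of stabilisers is proper because $M$ does not stabilise $T$.

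It remains to find a move that preserves admissibility. Since $M$ is not hidden on $B$, one of two cases occurs.

*$M$ moves a point of an unmarked cell $\beta$.* If $M$ stabilises $\beta$, switch that point, and then switch all of $\beta$ if it has become heavy. Otherwise $M$ moves every point of $\beta$. Switch a black point if there is one, and any point if not. In each case $\beta$ ends up not heavy.

*$M$ moves at least three points of a marked cell $\beta$.* If one of the moved points is white, switch it. So suppose that they are all black.

If $M$ does not stabilise $\beta$, then $\beta$ is entirely black and has at least three points. Switching one point leaves it heavy.

If $M$ stabilises $\beta$, we may take $T$ to be one moved point, or two moved points that do not form an orbit. At least one of these choices leaves $\beta$ unevenly split. Then switch all of $\beta$ if necessary to make it heavy. ∎

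For a union $U$ of atoms and an admissible $\Delta$, write $H(U,\Delta)=H_{\Delta\setminus U}$. This is the stabiliser obtained by ignoring the colours on $U$. Call $(U,\Delta)$ *tight* if there is no admissible $\Delta'$ for which $H(U,\Delta')$ is a proper subgroup of $H(U,\Delta)$.

**Lemma 11.** *Let $(U,\Delta)$ be tight. Suppose that $M\le H(U,\Delta)$ is not hidden on an atom $B$ outside $U$. Then there is a tight pair $(U\cup B,\Delta')$ such that $M$ is a non-normal subgroup of $H(U\cup B,\Delta')$.*

*Proof.* Choose an admissible $\Delta'$ for which $A=H(U\cup B,\Delta')$ is minimal subject to $A\le H(U\cup B,\Delta)$. Then $(U\cup B,\Delta')$ is tight.

Admissibility is a condition on each cell separately, so we may assume that $\Delta'\cap B=\Delta\cap B$. Then
$$H(U,\Delta')=A_{\Delta\cap B}\le H(U,\Delta),$$
and equality holds by tightness. In particular $M\le A$. If $M$ were normal in $A$, Lemma 10 would give an admissible $\Delta''$ with $H(U,\Delta'')<H(U,\Delta)$. This contradicts tightness. ∎

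**Proof of Theorem 2.** Put $q=a!$ and $L=\lceil\log_2q\rceil$. Assume that $\mu(G)>m(d,(2q+1)La)$. This bound depends only on $d$.

The *load* of an element or subgroup on $U$ is the number of atoms in $U$ on which it acts non-trivially. A *position* is a tight pair $(U,\Delta)$ together with an element $1\ne g\in H(U,\Delta)$ whose load on $U$ is at most $2qL$.

Suppose that no admissible colouring is asymmetric. Then there is a position with $U=\emptyset$. We show that every position leads to one with strictly larger $U$, which is impossible as $\Omega$ is finite.

Given a position, start with $M=\langle g\rangle$ and perform the following step $L$ times.

> Choose an atom $B$ outside $U$ on which $M$ is not hidden. Replace $(U,\Delta)$ by the tight pair $(U\cup B,\Delta')$ of Lemma 11, and replace $M$ by its normal closure in $H(U\cup B,\Delta')$.

Atoms are $H$-invariant, so taking a normal closure does not change the set of atoms on which $M$ acts non-trivially. Each step therefore raises the load by one, and the load never exceeds $(2q+1)L$. Proposition 9, with $R$ the union of the atoms counted by the load, shows that the required atom $B$ always exists.

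By Lemma 11, each step at least doubles $|M|$. So at the end $|M|\ge2q$.

The kernel of $M$ on any atom has index at most $q$. A uniformly random non-identity element of $M$ therefore acts trivially on that atom with probability at least
$$\frac{|M|/q-1}{|M|-1}\ge\frac1{2q}.$$
Hence some non-identity element of $M$ has load at most
$$\Bigl(1-\frac1{2q}\Bigr)(2q+1)L\le2qL.$$
This gives a position with strictly larger $U$. The contradiction proves Theorem 2, and with it Theorem 1. ∎

## Appendix. Cameron's Greedy Conjecture is false

When large symmetric groups are allowed, the partition calculation of [HR] can be used in the opposite direction, to force a prescribed subgroup into every smallest stabiliser.

A *greedy base* is built by repeatedly fixing a point in a longest orbit of the current stabiliser. Cameron [Ca] conjectured that greedy bases of a primitive group are at most a constant times larger than a smallest base. This holds for groups of diagonal type [HR] and for groups of odd order [BVR].

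**Theorem 12.** *For every $k$ there is an affine primitive group with a base of size $3$, all of whose greedy bases have size at least $k$.*

*Proof.* Call a non-trivial linear group $L$ on a finite vector space $V$ *good* if it has a unique longest orbit on $V$ and at least two regular orbits on $V\times V$. The group $\{\pm1\}$ on $\mathbb F_3$ is good. Let $\gamma(L)$ be the least size of a greedy base. Given a good $L$, we construct a good group $L'=(L\wr C_p)\wr S_m$ with $\gamma(L')\ge\gamma(L)+1$.

Let $x$ lie in the longest orbit of $L$, and let $p$ be a large prime. Let $M=L\wr C_p$ act on $V^p$, and put $y=(0,x,\dots,x)$. Then $M_y=L\times L_x^{p-1}$. For each $M$-orbit $\tau$, let $c_\tau$ be the order of its point stabilisers. Put
$$n_\tau=\lfloor|M_y|/c_\tau\rfloor,\qquad m=\sum_\tau n_\tau.$$

Each coordinate outside $x^L$ has a stabiliser strictly larger than $L_x$ in order. So if $n_\tau>0$, the vectors in $\tau$ have a bounded number of such coordinates, independently of $p$. Also $n_\tau\le|L|$. Hence $m$ is at most polynomial in $p$.

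On the other hand, $M$ has at least $(2^p-2)/p$ regular orbits on pairs of vectors. For large $p$ this exceeds $m$. Each choice of $m$ of these orbits gives a different regular orbit of $L'=M\wr S_m$ on pairs, so $L'$ has at least two.

A vector in $(V^p)^m$ with $k_\tau$ components in $\tau$ has an $L'$-stabiliser of order
$$\prod_\tau\prod_{j=1}^{k_\tau}jc_\tau.$$
This is a product of $m$ entries of the array $(jc_\tau)_{j\ge1,\tau}$. Exactly $m$ entries of the array are at most $|M_y|$, so the unique minimum occurs at $k_\tau=n_\tau$. Thus $L'$ is good.

The orbit of $y$ occurs exactly once in an optimal vector. The stabiliser of that vector therefore has the form $L\times A$, acting componentwise on a decomposition $V\oplus V'$. Longest orbits of such a product are products of longest orbits. So the later greedy steps run the greedy algorithm for $L$ on $V$, and $\gamma(L')\ge\gamma(L)+1$.

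Iterating from $\{\pm1\}$ gives good groups $L=\{\pm1\}\wr P$ over $\mathbb F_3$, with $P$ transitive and $\gamma(L)$ arbitrarily large. These groups are irreducible, so $V\rtimes L$ is primitive. It has a base of size $3$, and each of its greedy bases has size at least $1+\gamma(L)$. ∎
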